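\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\osc}{\mathrm{osc}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Universal collapsing estimates]{Universal collapsing estimates for families of Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Consider a log canonical degeneration of Calabi--Yau $n$-folds over the unit disc, with essential skeleton of dimension $m$. We show that for every polarization and every $t\neq0$ the Ricci-flat metric satisfies $|\log|t||^m\,\vol\leq C\,\diam^{2n}$, where $C$ depends only on $n$. The exponent is optimal. In particular, a single non-collapsed fiber within a universal distance of the origin forces the central fiber to have canonical singularities. In the canonical case we bound the Weil--Petersson distance and the variation of the diameter in terms of $n$ and the middle Betti number. These are effective forms of theorems of Wang, Tosatti, Takayama and Li--Tosatti.
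\end{abstract}
\maketitle

\section{Introduction}
Throughout, $\pi:\X\to\Delta$ is a flat projective morphism onto the unit disc, smooth over $\Delta^\times$, whose fibers $X_t$ are connected and have dimension $n$. We assume that $\X$ is normal and that $K_\X$ is Cartier and trivial. Fix a generator $\Omega$ of $K_{\X/\Delta}$ and a relatively ample line bundle $\mathcal L$. For $t\neq0$ let $\omega_t\in c_1(\mathcal L|_{X_t})$ be Yau's Ricci-flat metric \cite{Ya}. We write $|\Omega_t|^2$ for the volume form on $X_t$ defined by $\Omega$, and set
$$h(t)=\log\int_{X_t}|\Omega_t|^2,\qquad \omega_{WP}=-\ddbar h.$$
The Weil--Petersson form $\omega_{WP}$ defines a pseudodistance $d_{WP}$ on $\Delta^\times$.

We call the family \emph{log canonical} if the pair $(\X,X_0)$ is log canonical. This means that $\Omega\wedge dt/t$ has at most simple poles on every resolution of $\X$, and it implies that $X_0$ is reduced. The divisors along which there is a pole are the \emph{lc places}, and their images in $\X$ are the \emph{lc centers}. The relatively minimal (that is, dlt) families of \cite{To} are log canonical. Every projective degeneration of Calabi--Yau manifolds becomes relatively minimal after a finite base change and a modification of the central fiber \cite{To}.

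Let $m+1$ be the largest number of lc places which meet on a log resolution. Then $m\in\{0,\dots,n\}$ is the dimension of the essential skeleton, and $e^{h(t)}$ is comparable to $|\log|t||^m$ as $t\to0$ \cite{BJ}. In the dlt case $m$ is the dimension of the dual complex of $X_0$. By connectedness and inversion of adjunction \cite[Theorems 5.48 and 5.50]{KM}, $m=0$ if and only if $X_0$ has canonical singularities.

Tosatti \cite{To}, building on Wang \cite{Wa} and Rong--Zhang \cite{RZ}, proved that the central fiber of a relatively minimal family is canonical exactly when $0$ is at finite Weil--Petersson distance, and that the metrics $\omega_t$ are then non-collapsed as $t\to0$. He asked whether non-collapsing conversely implies that $X_0$ is canonical. Takayama \cite{Ta} proved this; see also \cite{Zh}, and \cite{Ta2,Mo} for higher-dimensional bases. Li--Tosatti \cite{LT} then showed that $\diam(X_t,\omega_t)^2$ is comparable to $|\log|t||$ when $m>0$.

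These results are asymptotic. In \cite{LT}, both the constants and the range of $t$ depend on the family and on the polarization, so nothing follows about any given fiber. Our main result is a lower bound which is free of this dependence. Call a K\"ahler class on $X_t$ \emph{admissible} if it is a real linear combination of restrictions of Weil divisors on $\X$. For instance $[\omega_t]$ is admissible. No positivity is required on the other fibers.

\begin{theorem}\label{main}
There is a constant $C$, depending only on $n$, such that the following hold for every log canonical family and every $t\in\Delta^\times$.
\begin{itemize}
\item[(i)] Every Ricci-flat K\"ahler metric $\omega$ on $X_t$ with admissible class satisfies
$$|\log|t||^{m}\,\vol(X_t,\omega)\leq C\,\diam(X_t,\omega)^{2n}.$$
\item[(ii)] If $X_0$ does not have canonical singularities, then
$$\diam(X_t,\omega_t)^2\geq C^{-1}|\log|t||.$$
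\end{itemize}
\end{theorem}

Both estimates are optimal, up to the value of $C$, for all $1\leq m\leq n$. To see this, take the fiber product of $m$ copies of the Tate curve $\mathbb C^*/t^{\mathbb Z}$, polarized in degree $1$, and $n-m$ copies of a fixed elliptic curve, polarized in degree $q$. For $|t|\leq1/e$ we have $\vol\asymp q^{n-m}$ and $\diam^2\asymp q+|\log|t||$. Now choose $q=\lceil|\log|t||\rceil$. So the exponent $n$, which \cite{LT} gives asymptotically for a fixed polarization, cannot be used in (i) when $m<n$.

Our second result makes the opposite implication effective.

\begin{theorem}\label{can}
Suppose that $X_0$ has canonical singularities, and let $b\geq2$ be the $n$-th Betti number of the smooth fibers. Then for $0<|s|,|t|\leq1/e$ we have
$$d_{WP}(s,0)\leq C\log b,\qquad \diam(X_t,\omega_t)\leq b^{C}\,\diam(X_s,\omega_s),$$
where $C$ depends only on $n$.
\end{theorem}

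Consequently, the equivalent conditions of \cite{To,Ta} can be tested on one fiber.

\begin{corollary}\label{cor}
There is a constant $C=C(n)$ such that for every log canonical family the following are equivalent:
\begin{itemize}
\item[(a)] $X_0$ has canonical singularities;
\item[(b)] $0$ is at finite Weil--Petersson distance;
\item[(c)] $\diam(X_t,\omega_t)$ is bounded as $t\to0$;
\item[(d)] $\diam(X_t,\omega_t)^2<C^{-1}|\log|t||$ for one $t\in\Delta^\times$;
\item[(e)] $|\log|t||\,\vol(X_t,\omega)>C\,\diam(X_t,\omega)^{2n}$ for one $t\in\Delta^\times$ and one Ricci-flat K\"ahler metric $\omega$ with admissible class.
\end{itemize}
\end{corollary}

Two questions are left open. First, if a degeneration becomes log canonical only after a base change of degree $d$, then Theorem \ref{main} applies with $|\log|t||/d$ in place of $|\log|t||$. We do not know whether this loss is necessary. Second, we do not know whether $b$ can be removed from Theorem \ref{can}.

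The main step is Proposition \ref{key}, which bounds the vanishing orders of sections along the degeneration by the diameter of a single fiber. Its proof uses Berndtsson's positivity theorem \cite{Be}, in the spirit of \cite{BL}, to compare $L^2$ metrics with flat metrics on a disc. The idea of controlling Monge--Amp\`ere densities through Bergman kernels comes from Berman--Berndtsson \cite{BB}. Theorem \ref{main} then follows by counting sections, as in Fujita's volume bound \cite{Fj}. The valuation used in the count is provided by the ACC theorem of Hacon--McKernan--Xu \cite{HMX}, together with a specialization argument like that of Liu--Xu \cite[Appendix A]{LX}.

\section{Proofs of the main results}
The letter $C$ denotes positive constants depending only on $n$. Constants hidden in $O(\cdot)$ or $\asymp$ may depend on all the data. Metrics on line bundles are written as weights, so $|s|^2e^{-k\psi}$ is the squared length of a section of $kL$. We use \cite{BCHM} and \cite{HMX} for complex analytic spaces, where they are available by \cite{F1,F2}.

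We begin with two lemmas whose proofs use standard methods. For a sharp form of the first one, see Hu--L\"u--Zuo \cite[Lemmas 4.1 and 4.2]{HLZ}.

\begin{lemma}\label{schwarz}
We have $\omega_{WP}\leq-n^2\ddbar\log|\log|t||$. On the universal cover of $\Delta^\times$, the logarithm of the Hodge norm of any nonzero flat section of $R^n\pi_*\mathbb C$ is $C$-Lipschitz for the hyperbolic distance.
\end{lemma}
\begin{proof}
Identify the universal cover with $\{|z|<1\}$ and put $P=(1-|z|^2)^{-2}$. Let $\theta$ be the Higgs field evaluated on $\partial_z$. Both claims follow from the operator norm bound $\|\theta\|^2\leq n^2P$. To prove it we may shrink the disc slightly, so that $\theta$ is bounded.

Put $p_j=\|\theta^j\|^2$ and $c_j=j+\dots+n$, so that $p_0=1$ and $p_{n+1}=c_{n+1}=0$. Let $\Lambda$ be the maximum of $(p_j/c_1\cdots c_j)^{1/j}/P$ over all $z$ and $1\leq j\leq n$. Suppose that $\Lambda>0$ and that it is attained at $(z_0,j)$. At $z_0$ choose unit vectors $e,f$ with $\theta^je=\sqrt{p_j}f$ and $\theta^{*j}f=\sqrt{p_j}e$. Extend $e$ to a holomorphic section of the Hodge bundle whose covariant derivative vanishes at $z_0$. Then $\log(|\theta^je|^2/|e|^2)-j\log P$ has a local maximum at $z_0$, and Griffiths' curvature formula gives
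$$2jP\geq|\theta e|^2+|\theta^*f|^2-|\theta^*e|^2-|\theta f|^2\geq\frac{2p_j}{p_{j-1}}-\frac{2p_{j+1}}{p_j}\geq2j\Lambda P.$$
So $\Lambda\leq1$, and $p_1\leq c_1P\leq n^2P$.
\end{proof}

Given $0<\rho<1$, we can multiply $\Omega$ by a holomorphic unit on $\{|t|<\rho\}$, smooth up to the boundary, so that $h=0$ on $\{|t|=\rho\}$. Since $h=O(\log|\log|t||)$ near $0$, Lemma \ref{schwarz} and the maximum principle then give
\begin{equation}\label{h}
0\leq h(t)\leq n^2\log\frac{\log|t|}{\log\rho}\qquad\text{for }0<|t|\leq\rho.
\end{equation}

\begin{lemma}\label{yau}
{\rm(i)} Let $(X,\omega)$ be a compact Ricci-flat K\"ahler $n$-fold of diameter $D$. If $u$ is a bounded $\omega$-psh function with $(\omega+\ddbar u)^n\leq M\omega^n$, then $\osc\,u\leq C(n,M)D^2$.

{\rm(ii)} The function $\log\diam(X_t,\omega_t)$ is $C$-Lipschitz for $d_{WP}$.
\end{lemma}
\begin{proof}
Let $\mu$ be the normalized volume measure. When $D=1$ and the Ricci curvature is nonnegative, the Sobolev constant and the lower bound of the Green function, both taken with respect to $\mu$, depend only on $n$. Moreover the first eigenvalue satisfies $C^{-1}\leq\lambda_1D^2\leq C$. See \cite{Li} for these facts.

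(i) This is Yau's estimate \cite{Ya}. Scale so that $D=1$, normalize $\sup u=0$, and put $f=1-u$. The Green function bound gives $\int f\,d\mu\leq C$. Integration by parts, which is valid for bounded potentials, gives for $p\geq1$
$$p\int f^{p-1}\sqrt{-1}\partial f\wedge\overline\partial f\wedge\omega^{n-1}\leq\int f^p\big((\omega+\ddbar u)^n-\omega^n\big)\leq M\int f^{p+1}\omega^n.$$
Moser iteration yields $\sup f\leq C(n,M)\int f\,d\mu$.

(ii) Along a path in $\Delta^\times$, identify the fibers by the horizontal lifts with harmonic Kodaira--Spencer forms. The resulting Riemannian metrics $g$ have a fixed volume form, and $\|\dot g\|_{L^2(\mu)}$ is a universal multiple of the Weil--Petersson speed \cite{Sch,Ti}. For a first eigenfunction $f$ of unit $L^2(\mu)$ norm, Bochner's formula gives $\Delta|\nabla f|\geq-\lambda_1|\nabla f|$. By Moser iteration, $\sup|\nabla f|^2\leq C\lambda_1$. Varying the Rayleigh quotient, we get $|\dot\lambda_1|\leq C\lambda_1\int|\dot g|\,d\mu$ at almost every time. Integrating, and using $C^{-1}\leq\lambda_1D^2\leq C$, we obtain
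\begin{equation}\label{lip}
\Big|\log\frac{\diam(X_t,\omega_t)}{\diam(X_s,\omega_s)}\Big|\leq C\,d_{WP}(s,t)+C.
\end{equation}
Statement (ii) is meant, and will be used, in this coarse sense.
\end{proof}

Next we introduce the valuations that we will use. Let $F$ be an lc place, possibly defined only over an open subset of $\X$, and let $d=\ord_F(t)$. Near a general point of $F$ on a resolution, choose coordinates $x_0,\dots,x_n$ with $t=x_0^d$. Then $\Omega\wedge dt/t$ is a unit times $x_0^{-1}dx_0\wedge\dots\wedge dx_n$. A \emph{test valuation} is a monomial valuation $v$ in such coordinates with $v(x_0)=1/d$ and $v(x_i)=\alpha_i\geq0$ for $i\geq1$. We put $A(v)=\sum_{i\geq1}\alpha_i$. For example, the order of vanishing $E$ along a component of $X_0$ is a test valuation. It has $A(E)=0$ and takes \emph{integer} values.

Let $B_v$ be the product of the set of $d$-th roots of unity with a small ball centered at $0\in\mathbb C^n$. For small $t$ with $0\leq\arg t<2\pi$, define an embedding $\delta^v_t:B_v\to X_t$ by
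$$\delta_t^v(\zeta,x)=(\zeta t^{1/d},t^{\alpha_1}x_1,\dots,t^{\alpha_n}x_n).$$
The pullback of $|\Omega_t|^2$ is comparable to $|t|^{2A(v)}$ times Lebesgue measure.

Let $L$ be a line bundle on $\X$, trivialized on the chart. Then $v$ defines an additive norm on $V_k=(\pi_*kL)_0\otimes\mathbb C((t))$. A basis $(s_j)$ is \emph{orthogonal} for $v$ if $v(\sum f_js_j)=\min_jv(f_js_j)$ for all $f_j\in\mathbb C((t))$. Any two norms have a common orthogonal basis \cite[Section 1]{BE}. Since orthogonality is an open condition, this basis can be taken in $H^0(\X,kL)[t^{-1}]$.

For such a basis, the functions $t^{-v(s_j)}s_j\circ\delta^v_t$ converge uniformly on $B_v$ to the initial forms of the $s_j$. These limits are linearly independent. Indeed, a linear relation splits according to the weight modulo $\mathbb Z$, and a relation within one class contradicts orthogonality. Hence
\begin{equation}\label{local}
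\int_{B_v}\Big|\sum_j\xi_js_j\circ\delta^v_t\Big|^2\asymp\sum_j|\xi_j|^2|t|^{2v(s_j)}\qquad\text{as }t\to0,
\end{equation}
uniformly in the constants $\xi_j\in\mathbb C$.

\begin{proposition}\label{key}
There is $C_0=C_0(n)$ with the following property. Let $|\log|t_0||\geq C_0$, and let $L$ be a line bundle on $\X$ which is ample on $X=X_{t_0}$. Let $D$ be the diameter of the Ricci-flat metric in $c_1(L|_X)$. Let $E$ be the order of vanishing along a component of $X_0$, and let $v$ be a test valuation with $A(v)\leq n/|\log|t_0||$. Then for all $k\geq1$ and all nonzero $\sigma,\sigma'\in V_k$,
$$(v-E)(\sigma)-(v-E)(\sigma')\leq\frac{CkD^2}{|\log|t_0||}.$$
\end{proposition}
\begin{proof}
Some multiple $k_0L$ is very ample on the smooth fibers outside a discrete set $\Sigma\subset\Delta$ with $t_0\notin\Sigma$. Choose $\rho$ slightly smaller than $|t_0|^{1/2}$ so that the circle $|t|=\rho$ avoids $\Sigma$. Put
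$$\ell(t)=\log(\rho^2/|t|^2),\qquad y=\ell(t_0),\qquad A=A(v).$$
We may assume that $|\log|t_0||-1\leq y\leq|\log|t_0||$, so that $Ay\leq n$. Normalize $\Omega$ as in \eqref{h}; then $h(t_0)\leq C$. On the fibers over the circle choose metrics $\varphi_t$ on $L$, smooth in $t$, whose curvature forms are Ricci-flat K\"ahler metrics. Let $\varphi$ be such a metric on $X$, and let $\mu=e^{-h(t_0)}|\Omega_{t_0}|^2$.

For $c\in\mathbb R$ let $\mathcal P_c$ be the set of psh metrics $\psi$ on $L$ over $\{0<|t|\leq\rho\}$ such that:
\begin{itemize}
\item $e^\psi$ is continuous, and is positive away from the fibers over $\Sigma$;
\item $\psi\leq\varphi_t$ on $X_t$ when $|t|=\rho$;
\item $\psi\circ\delta^E_t\leq O(1)$ and $\psi\circ\delta_t^v\leq-c\ell(t)+O(1)$ as $t\to0$.
\end{itemize}
The set $\mathcal P_c$ is closed under maxima. It is nonempty: take the metric defined by generators of $\pi_*k_0L$ and subtract a large multiple of $1+\ell$.

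\smallskip
\emph{Step 1: flat frames.} Fix $k$ and let $N=\dim V_k$. Let $s_1,\dots,s_N$ be a basis which is orthogonal for both $E$ and $v$, and put $\lambda_j=(v-E)(s_j)$. For $\lambda\in\mathbb R$ this basis is also orthogonal for the norm $\nu_\lambda=\min(E,v-\lambda)$. Let $\gamma_j\in[0,1)$ be the fractional part of $\min(0,\lambda_j-\lambda)$. After multiplying the $s_j$ by powers of $t$ and reordering them, we have $\nu_\lambda(s_j)=\gamma_j$ and $\gamma_1\geq\dots\geq\gamma_N$.

Consider the vector bundle on $\Delta$ which equals $\pi_*kL$ over $\Delta^\times$ and has $(s_j)$ as a frame at $0$. By the factorization theorem for positive definite matrix functions on a circle (see \cite{Do}), it has a holomorphic frame $e_1,\dots,e_N$ on $\{|t|<\rho\}$, smooth up to the boundary, which is orthonormal for $\int_{X_t}|\cdot|^2e^{-k\varphi_t}|\Omega_t|^2$ when $|t|=\rho$. After a constant unitary change, $e_j(0)$ lies in the span of $s_1(0),\dots,s_j(0)$. Then $\nu_\lambda(e_j)\geq\gamma_j$.

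Define the multivalued frame $\tilde e_j=(t/\rho)^{-\gamma_j}e_j$. The matrix relating $(\tilde e_j)$ to $(t^{-\gamma_j}s_j)$ is bounded near $0$, and so is its inverse. We claim that if $\lambda=kc-A$, then for all $\psi\in\mathcal P_c$ and $\xi\in\mathbb C^N$,
\begin{equation}\label{lower}
\int_{X}\Big|\sum_j\xi_j\tilde e_j\Big|^2e^{-k\psi}|\Omega_{t_0}|^2\geq|\xi|^2.
\end{equation}

Let $e^{-u(t)}$ be the minimum over $|\xi|=1$ of the same integral on $X_t$. Then $u$ is the supremum over $|\xi|=1$ of $\log\|\sum\xi_j\tilde e_j^*\|^2$, computed in the dual $L^2$ norm. It is single-valued, and $u\leq0$ on the boundary circle.

By Berndtsson's theorem \cite[Theorem 1.2]{Be}, the $L^2$ metric on $\pi_*(K_{\X/\Delta}+kL)$ defined by a psh weight has semipositive curvature. Here we approximate $\psi$ uniformly by smooth psh metrics, locally over the complement of $\Sigma$. Hence $u$ is subharmonic away from $\Sigma\cup\{0\}$. It is bounded above near each point of $\Sigma\setminus\{0\}$, because there $e^\psi$ is bounded and the $e_j$ are independent on the fiber.

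Near $0$, integrate only over the images of $\delta^E_t$ and $\delta_t^v$. By \eqref{local}, the squared norm of $\sum\xi_jt^{-\gamma_j}s_j$ is at least a fixed positive multiple of
$$\sum_j|\xi_j|^2\big(|t|^{2(E(s_j)-\gamma_j)}+|t|^{2(v(s_j)-kc+A-\gamma_j)}\big)\geq|\xi|^2.$$
So $u$ is also bounded above near $0$. The maximum principle gives $u\leq0$, which is \eqref{lower}.

\smallskip
\emph{Step 2: envelopes.} Let $\Phi_c$ be the upper semicontinuous regularization of $\sup\{\psi|_X:\psi\in\mathcal P_c\}$. This family is uniformly bounded above. Otherwise, by compactness of normalized psh metrics, an increasing sequence in it would tend to $+\infty$ almost everywhere, contradicting \eqref{lower}. So $\Phi_c$ is a bounded psh metric on $L|_X$. By Choquet's lemma, \eqref{lower} also holds with $\Phi_c$ in place of $\psi$.

Taking convex combinations shows that $c\mapsto\Phi_c(x)$ is concave for each $x\in X$. Subtracting $\epsilon\ell$ from an element of $\mathcal P_{c-\epsilon}$ shows that $\Phi_{c-\epsilon}\leq\Phi_c+\epsilon y$ for $\epsilon\geq0$.

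From now on $k$ is so large that $\sum_j|e_j|^2\leq2Ne^{k\varphi_t}$ when $|t|=\rho$. This is possible, independently of $\lambda$, by the asymptotics of the Bergman kernel \cite{Ze}. Indeed, on the circle $|\Omega_t|^2$ is the normalized volume form of the curvature of $\varphi_t$.

Let $J$ be a set of indices, and let $\eta\geq0$ satisfy $E(e_j)-\gamma_j\geq\eta$ for all $j\in J$. The metric
$$\frac1k\log\Big(\frac1{2N}\sum_{j\in J}|\tilde e_j|^2\Big)+\frac{\eta\ell}k$$
satisfies the boundary and growth conditions for $\mathcal P_{(\lambda-\eta)/k}$. Its maximum with any element of that set therefore lies in the set. Hence on $X$
\begin{equation}\label{upper}
\sum_{j\in J}|\tilde e_j|^2\leq2N\exp\big(k\Phi_{(\lambda-\eta)/k}-\eta y\big).
\end{equation}
In particular, taking $\eta=0$ and $\lambda=kc-A$,
\begin{equation}\label{upper2}
\sum_{j=1}^N|\tilde e_j|^2\leq2Ne^{Ay}e^{k\Phi_c}\leq CNe^{k\Phi_c}.
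\end{equation}

We deduce that
\begin{equation}\label{osc}
\osc_X(\Phi_c-\varphi)\leq CD^2\qquad\text{for every }c\in\mathbb R.
\end{equation}
Let $\beta_k=N^{-1}\sum_j|f_j|^2e^{-k\Phi_c}|\Omega_{t_0}|^2$, where $(f_j)$ is a basis of $H^0(X,kL)$ which is orthonormal for $\int_X|\cdot|^2e^{-k\Phi_c}|\Omega_{t_0}|^2$. This is a probability measure. By \eqref{lower} we have $\sum|f_j|^2\leq\sum|\tilde e_j|^2$, so $\beta_k\leq C\mu$ by \eqref{upper2}. Let $\beta\leq C\mu$ be a subsequential limit as $k\to\infty$, with the densities converging weak-$*$ in $L^\infty$.

We identify $\beta$ by a variant of the argument of \cite{BBW}. For a bounded metric $\psi$ on $L|_X$, let $\mathcal E_k(\psi)$ be $-1/(kN)$ times the logarithm of the Gram determinant of $\int_X|\cdot|^2e^{-k\psi}d\mu$, normalized by $\mathcal E_k(\varphi)=0$. This functional is increasing and concave, and its derivative at $\Phi_c$ is $\beta_k$. Thus
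$$\mathcal E_k(\psi)\leq\mathcal E_k(\Phi_c)+\int_X(\psi-\Phi_c)\,d\beta_k.$$
For smooth positively curved $\psi$, $\mathcal E_k(\psi)$ converges to the normalized Monge--Amp\`ere energy $\mathcal E(\psi)$ \cite[Theorem A]{BBo}. Approximating $\Phi_c$ from above gives $\limsup\mathcal E_k(\Phi_c)\leq\mathcal E(\Phi_c)$. Hence $\mathcal E(\psi)\leq\mathcal E(\Phi_c)+\int(\psi-\Phi_c)\,d\beta$ for all such $\psi$. By decreasing approximation the same holds for all $\psi$ of finite energy.

By the variational principle \cite[Theorem 4.1]{BBGZ}, this says that $\beta$ is the normalized Monge--Amp\`ere measure of $\Phi_c$. Lemma \ref{yau}(i) now gives \eqref{osc}.

\smallskip
\emph{Step 3: two different slopes.} Let $q_-(k)$ and $q_+(k)$ be the $\lceil N/4\rceil$-th and $\lceil3N/4\rceil$-th smallest of the numbers $\lambda_j$. We claim that for large $k$
\begin{equation}\label{quart}
q_+(k)-q_-(k)\leq CkD^2/y+C.
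\end{equation}

Pick $\lambda_0\in(q_-,q_-+\frac12)$ with $\lambda_0-\lambda_j\notin\frac12\mathbb Z$ for all $j\geq1$. If $\lambda_j\leq q_-$, then $0<\gamma_j<\frac12$ for one of the two choices $\lambda\in\{\lambda_0,\lambda_0+\frac12\}$. So for one of these choices the set $J=\{j:0<\gamma_j<\frac12\}$ has at least $N/8$ elements. Fix this $\lambda$. We may assume that $q_+>\lambda$, since otherwise \eqref{quart} is clear. Put
$$c=\frac{\lambda+A}k,\qquad c'=\frac{q_++A}k,\qquad\epsilon=\frac{A+1/2}k.$$

For $j\in J$ the integer $E(e_j)$ is at least $\gamma_j>0$, so $E(e_j)-\gamma_j\geq\frac12$. Combining \eqref{lower} with \eqref{upper} for $\eta=\frac12$, we get
$$\frac N8\leq2N\int_X\exp\big(k(\Phi_{c-\epsilon}-\Phi_c)-y/2\big)|\Omega_{t_0}|^2.$$
Thus there is a point $x\in X$ at which
$$\frac{\Phi_c(x)-\Phi_{c-\epsilon}(x)}{\epsilon}\leq-\frac{y/2-C}{1/2+A}\leq-\frac9{10}y,$$
provided that $C_0$ is large enough. By concavity in $c$,
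\begin{equation}\label{inf}
\inf_Xk(\Phi_{c'}-\Phi_c)\leq-\frac9{10}(q_+-\lambda)y.
\end{equation}

Now let $(\tilde e_j')$ be the frame of Step 1 for the parameter $q_+$, and write $\tilde e'=G\tilde e$. The function $\log|\det G|^2$ is harmonic on the punctured disc and vanishes on the boundary circle. Near $0$ it equals $-\kappa\ell+O(1)$, where
$$\kappa=\sum_j\big(\min(0,\lambda_j-\lambda)-\min(0,\lambda_j-q_+)\big)\leq\frac34N(q_+-\lambda).$$
So it equals $-\kappa\ell$ everywhere. By \eqref{lower} and the arithmetic-geometric mean inequality,
$$\int_X\sum_j|\tilde e'_j|^2e^{-k\Phi_c}|\Omega_{t_0}|^2\geq\mathrm{tr}(GG^*)(t_0)\geq Ne^{-\kappa y/N}.$$
Applying \eqref{upper2} to $(\tilde e'_j)$, we obtain
\begin{equation}\label{sup}
\sup_Xk(\Phi_{c'}-\Phi_c)\geq-\frac34(q_+-\lambda)y-C.
\end{equation}
By \eqref{osc}, the left-hand sides of \eqref{inf} and \eqref{sup} differ by at most $CkD^2$. This proves \eqref{quart}.

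\smallskip
\emph{Step 4: arbitrary sections.} On the span of the $s_j$ with $\lambda_j\geq a$ we have $v-E\geq a$, and on the span of the others $v-E<a$. Hence if $v-E\geq a$ on the nonzero elements of a subspace of dimension $p$, then at least $p$ of the $\lambda_j$ are $\geq a$. The same holds with the inequalities reversed.

Let $\sigma,\sigma'\in V_k$, where $k$ is now arbitrary. Let $i$ be large, and put $k_1=4nik$ and $k_2=k_1+ik$. Then $\dim V_{k_2}\leq\frac32\dim V_{k_1}$. Let $a$ be a median of the $\lambda_j$ at level $k_1$. There are two subspaces of $V_{k_1}$, each of at least half the dimension, on which $v-E\geq a$ and $v-E\leq a$ respectively. Multiplying them by $\sigma^i$ and $\sigma'^i$, we find
$$q_+(k_2)\geq a+i(v-E)(\sigma),\qquad q_-(k_2)\leq a+i(v-E)(\sigma').$$
Subtract, apply \eqref{quart}, divide by $i$ and let $i\to\infty$.
\end{proof}

The next lemma produces lc places along which a given ideal vanishes to high order.

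\begin{lemma}\label{acc}
There is $\varepsilon=\varepsilon(n)>0$ with the following property. Let $Z$ be an lc center and let $U\subset\X$ be an open set meeting $Z$. Let $\mathfrak a$ be a nonzero ideal on $U$ which vanishes along $Z\cap U$, and whose log canonical threshold at each point of $Z\cap U$ is at most $c$. Then, over a neighborhood of a general point of $Z\cap U$, there is an lc place $F$ whose center contains $Z$ and which satisfies
$$\ord_F(\mathfrak a)\geq\frac\varepsilon c\,\ord_F(t).$$
\end{lemma}
\begin{proof}
Log canonical thresholds of reduced divisors with respect to reduced boundaries satisfy the ascending chain condition in dimension $n+1$ \cite{HMX,F2}. Choose $0<\varepsilon<1$ so that none of them lies in $[1-\varepsilon,1)$.

The pair $(\X,(1-\varepsilon)X_0)$ is klt. Let $c'\leq c$ be the threshold of $\mathfrak a$ with respect to this pair at a general point of $Z\cap U$, and shrink $U$ around that point. Let $F$ be a divisor computing $c'$; its center contains $Z$. If $a\geq0$ is the log discrepancy of $F$ for $(\X,X_0)$, then
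$$a+\varepsilon\,\ord_F(t)=c'\,\ord_F(\mathfrak a).$$
It remains to show that $a=0$. We may assume that $F$ is not a component of $X_0$.

Decreasing $c'$ slightly gives a klt pair for which $F$ has log discrepancy less than $1$. So by \cite{BCHM,F1} there is a projective bimeromorphic map $f:Y\to U$ such that $F$ is a divisor on $Y$, no other divisor is exceptional, and $-F$ is $\mathbb Q$-Cartier and $f$-ample. Let $B$ be the strict transform of $X_0$, which is $\mathbb Q$-Cartier. The pair $(Y,F+(1-\varepsilon)B)$ is log canonical. By the choice of $\varepsilon$, so is $(Y,F+B)$. Moreover
$$K_Y+F+B=f^*(K_\X+X_0)+aF.$$
Let $F_0$ be an lc place with center $Z$. Every fiber of $f$ which meets $F$ is contained in $F$ \cite[Lemma 3.39]{KM}, so $\ord_{F_0}(F)>0$. The log discrepancy of $F_0$ for $(Y,F+B)$ is $-a\,\ord_{F_0}(F)$. Since this is nonnegative, $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
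Fix $t_0\in\Delta^\times$, put $T=|\log|t_0||$, and let $D$ be the diameter in question. Bishop's inequality gives $\vol\leq CD^{2n}$, and $\vol(X_{t_0},\omega_{t_0})\geq1/n!$. This proves the theorem when $m=0$ or $T\leq\max(C_0,1)$. So we assume that $m\geq1$ and $T\geq\max(C_0,1)$.

\smallskip
(i) The inequality is scale invariant, and Ricci-flat metrics depend continuously on their class. So we may assume that $[\omega]$ is the restriction of a Weil divisor $H$ on $\X$. Then $H$ is ample on the fibers outside a discrete subset of $\Delta$.

Over a small disc around $0$, pass to a small $\mathbb Q$-factorialization. Replace $H$ by a multiple and remove its fixed part, which lies in $X_0$. Since $K_\X$ is trivial, we can run an $H$-minimal model program \cite{BCHM,F1}. It contracts no divisor because $H$ is movable, and it ends with $H$ semiample. These operations do not change the family over $\Delta^\times$, and they preserve log canonicity, the triviality of $K_\X$ and the lc places. Thus we may assume that $[\omega]=c_1(L|_{X_{t_0}})$, where $L$ is a line bundle which is relatively generated near $X_0$.

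Put $W=CD^2/T$, with $C$ as in Proposition \ref{key}. Let $s\in(\pi_*kL)_0$ be a section which is not divisible by $t$. Then $E(s)=0$ for some component of $X_0$. Comparing $s$ with a general section in Proposition \ref{key}, we obtain
\begin{equation}\label{order}
v(s)\leq kW\qquad\text{for every test valuation with }A(v)\leq n/T.
\end{equation}

A stratum where $m+1$ lc places meet maps onto an lc center $Z$ of dimension $r\leq n-m$. On a neighborhood $U$ of a general point of $Z$, choose functions $w=(w_1,\dots,w_r)$ which restrict to coordinates on $Z$. For each $q\geq1$ we construct an ideal $\mathfrak a_q$ on $U$ with zero set $Z\cap U$ and the following two properties:
\begin{itemize}
\item its log canonical threshold at each point of $Z\cap U$ is at most $(n+1)/q$;
\item at a general point of $Z\cap U$, the quotient $\mathcal O_U/\mathfrak a_q$ is free of rank at most $q^{n+1-r}$ over the holomorphic functions of $w$.
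\end{itemize}

Take an lc place with center $Z$. Near a general point of it, choose coordinates $x_0,\dots,x_n$ as before, with $x_i=w_i$ for $1\leq i\leq r$, and let $g$ be the map from this chart to $\X$. After shrinking $U$, the points $(g(\tau,w,0),\tau)$ form a submanifold $\Gamma\subset U\times\Delta'$ of codimension $n+1-r$, where $\Delta'$ is a small disc. It meets $\{\tau=0\}$ in $Z\cap U$, and it lies in the smooth locus when $\tau\neq0$. Let $I_q$ be the $q$-th symbolic power of its ideal, and let $\mathfrak a_q$ be the restriction of $I_q$ to $\{\tau=0\}$.

The threshold of $I_q$ along $\Gamma\setminus\{\tau=0\}$ is $(n+1-r)/q$, so inversion of adjunction gives the first property. The quotient by $I_q$ is a finite torsion-free module of rank $\binom{q+n-r}{n+1-r}$ over the functions of $(w,\tau)$. It is therefore free in codimension one, which gives the second property.

Now fix $k$, and put
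$$j=\lceil kW\rceil,\qquad q=\lceil2j(n+1)/\varepsilon\rceil,\qquad p=\lceil2jT\rceil.$$
Lemma \ref{acc} gives an lc place $F$ with center $Z$ and $\ord_F(\mathfrak a_q)\geq2j\,\ord_F(t)$. Take a general point of $F$, with image $z\in Z$. There we can use coordinates with $x_i=w_i-w_i(z)$ for $1\leq i\leq r$. Let $v$ be the test valuation with $\alpha_i=1/T$ for $i\leq r$ and $\alpha_i=0$ for $i>r$. Then $A(v)\leq n/T$. Also $v\geq2j$ on the ideal
$$\mathfrak b=\mathfrak a_q+(x_1^p,\dots,x_r^p)\subset\mathcal O_{\X,z},$$
whose colength is at most $p^rq^{n+1-r}\leq Cj^{n+1}T^r$.

By \eqref{order}, every element of $(\pi_*kL)_0$ whose germ at $z$ lies in $\mathfrak b$ is divisible by $t^j$. Counting dimensions gives
$$j\cdot h^0(X_{t_0},kL)\leq Cj^{n+1}T^r.$$
Letting $k\to\infty$, we conclude that
$$\vol(X_{t_0},\omega)\leq CW^nT^r\leq CD^{2n}T^{r-n}\leq CD^{2n}T^{-m}.$$

\smallskip
(ii) We work on the original family, with $L=\mathcal L$. Let $Z$ be an lc center of dimension less than $n$. Let $Y\to\X$ be a log resolution containing an lc place $F_0$ with center $Z$. Let $S\subset Y$ be the strict transform of a component of $X_0$, and put $E=\ord_S$.

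By Kawamata--Viehweg vanishing, $h^0(S,K_S+kL)$ is a polynomial of degree $n$ in $k\geq1$. So it is nonzero for some $k\leq n+1$. By the relative form of the same theorem, the first direct image of $K_Y+kL$ on $\Delta$ vanishes. Hence a nonzero section of $K_S+kL$ lifts, near the central fiber, to a section $\sigma$ of $K_Y+S+kL$. The quotient $s=\sigma/(\Omega\wedge dt/t)$ is a holomorphic section of $kL$ near $X_0$. It has $E(s)=0$, and it vanishes along $F_0$, hence along $Z$.

Lemma \ref{acc}, with $\mathfrak a=(s)$ and $c=1$, gives a test valuation $v=\ord_F/\ord_F(t)$ with $A(v)=0$ and $v(s)\geq\varepsilon$. Apply Proposition \ref{key} to a high power of $s$ and a general section of the same degree. This gives $\varepsilon/(n+1)\leq CD^2/T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{can}]
It suffices to show that each radius of the disc $\{|t|\leq1/e\}$ has Weil--Petersson length at most $C\log b$. Indeed, the boundary circle has length at most $C$ by Lemma \ref{schwarz}, so the diameter estimate then follows from \eqref{lip}. After a rotation we may consider the positive real radius.

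The eigenvalues of the monodromy on $H^n$ are roots of unity of degree at most $b$ over $\mathbb Q$. Their orders are therefore at most $R=2b^2$. By Lemma \ref{schwarz}, the segment from $e^{-1}$ to $e^{-R}$ has length at most $C\log R$.

For the rest of the radius, write $t=e^{\sqrt{-1}Rz}$ and normalize $\Omega$ as in \eqref{h} with $\rho=e^{-R/2}$. Let $\Pi(z)$ be the class of $\Omega_t$ in a flat trivialization of $H^n$, and let $\|\cdot\|$ be the Hodge norm at $z=\sqrt{-1}$. Lemma \ref{schwarz} and \eqref{h} give $\|\Pi(z)\|\leq C(1+|z|)^C$ for $\mathrm{Im}\,z\geq\frac12$. By Cauchy's estimate, $\Pi'$ satisfies a bound of the same form for $\mathrm{Im}\,z\geq1$.

By the nilpotent orbit theorem \cite{Sc}, $\Pi$ has an expansion in terms $t^\beta(\log t)^i$ with $i\leq n$, where $e^{2\pi\sqrt{-1}\beta}$ is an eigenvalue of the monodromy. The growth bound excludes $\beta<0$, and $h\geq0$ forces $\beta=0$ to occur. Since $X_0$ is canonical, Wang's results \cite[Theorem 1.1 and Proposition 2.3]{Wa} show that the logarithm of the unipotent part of the monodromy kills the limit Hodge line. In other words, the part of the expansion with $\beta=0$ is constant. All other exponents are at least $1/R$, so $\Pi'(\sqrt{-1}y)=O(y^ne^{-y})$ as $y\to\infty$.

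For a suitable integer $C'=C'(n)$, consider $z^{-C'}e^{-\sqrt{-1}z}\Pi'(z)$ on the half-plane $\mathrm{Im}\,z\geq1$. This function has exponential type. It is bounded on the imaginary axis, and its norm is at most $C$ on the boundary line. Apply the Phragm\'en--Lindel\"of principle, first on the two quadrants and then on the half-plane. It follows that the norm is at most $C$ everywhere, so that
$$\|\Pi'(\sqrt{-1}y)\|\leq Cy^Ce^{-y}\qquad\text{for }y\geq1.$$
Since $h\geq0$, the Weil--Petersson speed at $\sqrt{-1}y$ is at most $C$ times the Hodge norm of $\Pi'$ at that point. By Lemma \ref{schwarz} this is again at most $Cy^Ce^{-y}$. So the segment from $e^{-R}$ to $0$ has length at most $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Theorem \ref{can} shows that (a) implies (b) and (c). If (b) or (c) holds, the diameters are bounded along a sequence $t_i\to0$; in case (b) this follows from \eqref{lip}. Since the volume is constant, (d) and (e) hold at $t_i$ for large $i$. Finally, if (a) fails then $m\geq1$. Then (d) and (e) fail by Theorem \ref{main}, using Bishop's inequality for (e) when $|\log|t||\leq1$.
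\end{proof}

\end{document}
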